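# The six-vertex height function for all weights with |Δ| < 1: convergence to the Gaussian free field at a polynomial rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero-slope six-vertex height function converges to the Gaussian free field for all positive weights $a,b,c$ with $|\Delta|<1$. The anisotropy may vary from row to row. Correlations of every order converge at a polynomial rate. We also expand the variance of a height difference up to a universal constant and a power-law error.

## 1. Introduction

### 1.1 The model

Index the faces of the square lattice by $u=(x,y)\in\mathbb Z^2$. A six-vertex configuration is a function $h$ on faces, modulo constants, that changes by $\pm1$ between adjacent faces. A vertex has weight $a$ if its north-east and south-west faces have different heights, weight $b$ if its other two faces do, and weight $c$ otherwise. Put $\Delta=(a^2+b^2-c^2)/2ab$.

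Fix $\Delta=-\cos\zeta$ with $0<\zeta<\pi$, and set
$$\gamma=\frac\zeta\pi,\qquad \sigma^2=\frac2{\arccos\Delta},\qquad s(\theta)=\frac{\sin\gamma\theta}{\sin\zeta}.$$
Up to a common factor, the positive triples with this $\Delta$ are $(a,b,c)=(s(\pi-\theta),s(\theta),1)$ with $0<\theta<\pi$.

Fix $\theta_*\in(0,\pi/2]$. Give the vertices between face rows $y-1$ and $y$ an arbitrary angle $\theta_y\in[\theta_*,\pi-\theta_*]$. The model is *homogeneous* if $\theta_y$ is constant, and *isotropic* if $\theta_y\equiv\pi/2$. Distances refer to the embedding
$$z(0,0)=0,\qquad z(x+1,y)-z(x,y)=1,\qquad z(x,y)-z(x,y-1)=e^{\mathrm i\theta_y}.$$
For $\xi\in\mathbb C$, let $h_\delta(\xi)=h(u)$ when $\xi/\delta$ lies in the half-open rhombus with lower-left corner $z(u)$.

On a cylinder of even circumference $L$, the row transfer matrices form a commuting family closed under transposition. In the balanced sector, where the horizontal increments sum to zero, they therefore share a left and right Perron unit vector $\Omega_L$. Weighting the bottom and top rows by $\Omega_L$ defines a measure on the infinite cylinder. In the homogeneous case this is the limit of balanced tori used in [1, 2]. A *plane state* $\mathbb P$ is any weak limit point as $L\to\infty$.

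For faces $u_j,u_j'$ at positions $z_j,z_j'$, write
$$\Phi=\mathbb E\prod_{j=1}^k\big(h(u_j')-h(u_j)\big),\qquad 
\Psi=\sum_{\text{pairings}}\ \prod_{\{j,l\}}\frac{\sigma^2}{2\pi}\log\frac{|z_j-z_l'|\,|z_j'-z_l|}{|z_j-z_l|\,|z_j'-z_l'|}.$$
Thus $\Psi$ is the corresponding correlation of $\sigma\Gamma$, where $\Gamma$ is the Gaussian free field (GFF) with kernel $-\frac1{2\pi}\log|\xi-\xi'|$.

### 1.2 Previous results

Duminil-Copin, Kozlowski, Lammers and Manolescu [1] proved convergence to $\sigma\Gamma$ for $-1\le\Delta\le-\frac12$. For $a\ne b$ they obtain correlations and finite-dimensional marginals, but not convergence in Hölder spaces. OpenAI [2] proved convergence for all $-1\le\Delta<1$ when $a=b$. Neither theorem gives a rate.

Averous, Duminil-Copin, He, Lammers and Manolescu [3] transfer full-plane convergence to domains when $a=b$ and $\Delta\le\frac12$. Finer results are known at $\Delta=0$ through dimers [6], and for small $|\Delta|$ by renormalisation [7, 8].

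### 1.3 New results

From now on $c,C$ denote positive constants that may depend on $\Delta$, $\theta_*$ and $k$.

**Theorem 1.** *Let $|\Delta|<1$, let $\mathbb P$ be any plane state, let $k\ge2$, and put $\nu=\gamma^2/(320k(k+2))$.*

*(a) Suppose the $2k$ faces lie within distance $n$ of one another. If the model is homogeneous and faces from different pairs are at distance at least $n^{1-\nu}$, then*
$$|\Phi-\Psi|\le Cn^{-\nu}.$$
*For arbitrary row angles, the same holds if the ordinates of faces from different pairs differ by at least $n^{1-\nu}$.*

*(b) Let $f_1,\dots,f_k$ be bounded by $1$, have integral zero, and be supported in a common disc of radius $1$. For arbitrary row angles and $\delta\le1$,*
$$\Big|\mathbb E\prod_j\langle h_\delta,f_j\rangle-\mathbb E\prod_j\langle\sigma\Gamma,f_j\rangle\Big|\le C\delta^{\nu}.$$

*(c) For arbitrary row angles, $h_\delta\to\sigma\Gamma$ in law in $\mathcal C^\alpha_{\rm loc}$ modulo constants, for every $\alpha<0$. Convergence in law also holds jointly against compactly supported finite signed measures $\varphi$ of mass zero with $\iint\big|\log|\xi-\xi'|\big|\,d|\varphi|\,d|\varphi|<\infty$.*

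**Theorem 2.** *There is a constant $C_\Delta$, depending only on $\Delta\in(-1,1)$, with the following property. For arbitrary row angles, every plane state, and all faces with $r=|z(u)-z(u')|>0$,*
$$\mathbb E\big(h(u)-h(u')\big)^2=\frac{\sigma^2}{\pi}\log r+C_\Delta+O\big(r^{-\min(2,\,4\gamma)}\big).$$

Outside the perturbative region, the following are new:

- convergence for $a\neq b$ and $-\frac12<\Delta<1$;
- Hölder convergence for anisotropic and row-dependent weights;
- the rates and the constant term, even when $a=b$.

Together with the case $\Delta=-1$ of [1, Theorem 3.3], this gives the GFF limit for every positive triple $(a,b,c)$ with $-1\le\Delta<1$.

For $\Delta\ge0$, which includes square ice, the error in Theorem 2 is $O(r^{-2})$. This is optimal at $\Delta=0$, where row increments at distance $n$ have covariance $-2(1-(-1)^n)/(\pi n)^2$. We claim no rate at $\Delta=-1$, and we do not prove that the anisotropic limit point is unique.

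### 1.4 Inputs and method

Besides the Yang–Baxter equation [5] and standard analysis, we use two results about the isotropic model.

**Input A** ([2, main theorem]; for $\Delta\le-\frac12$, [1, Theorems 2.2 and 2.8]). *The isotropic cylinder measures converge as $L\to\infty$. The correlations $\mathbb E\prod_j(h_\delta(z_j')-h_\delta(z_j))$ converge to $\Psi$ as $\delta\to0$, locally uniformly over tuples of disjoint pairs.*

**Input B** (Lieb's formula, proved in [4, Theorem 1]). *With weights $(s(\frac\pi2),s(\frac\pi2),1)$, the $L$-th root of the largest transfer-matrix eigenvalue tends to $\varkappa(\frac\pi2)$, where*
$$\varkappa(\theta)=s(\pi-\theta)\exp\int_0^\infty\frac{\sinh(2\gamma\theta t)\,\sinh((\pi-\zeta)t)}{t\,\cosh(\zeta t)\,\sinh(\pi t)}\,dt .$$

The main step is Proposition 8. It compares any admissible model at scale $N$ with any other at scale $eN$, with a polynomial error. Input A then identifies the limit.

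The use of transfer-matrix spectral measures, and of rigid translations across a cut, follows [1]. Inner-function spectra, their dilation invariance and the separation of two chiralities appear in [2], where they rest on Bethe-ansatz determinants. We derive operator-norm versions from fusion and the inversion relation [9]. Lemma 5 is a form of Baxter's $Z$-invariance and of lattice Lorentz invariance [10]. Rows with opposite imaginary parameters are borrowed from the light-cone construction [11].

## 2. Transfer matrices

Let $S=\{0\le\operatorname{Re}\theta\le\pi\}$ and $\theta_1=\frac{\pi}{2\zeta}\min(\zeta,\pi-\zeta)$. The identity
$$\int_0^\infty\frac{2\sinh pt\,\sinh qt}{t\sinh\pi t}\,dt=\log\frac{\cos\frac{p-q}2}{\cos\frac{p+q}2}$$
gives $\varkappa(\theta)=\varkappa(\pi-\theta)$. So $\varkappa$ is holomorphic and zero-free for $-2\theta_1<\operatorname{Re}\theta<\pi+2\theta_1$, and $\log\varkappa=O(1+|\theta|)$ on $S$. Moreover,
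$$\varkappa(\theta)\varkappa(\theta+\pi)=s(\pi-\theta)s(\pi+\theta),\qquad|\varkappa(\mathrm it)|=|s(\pi-\mathrm it)|\quad(t\in\mathbb R).$$

With $a=s(\pi-\theta)$ and $b=s(\theta)$, define
$$R(\theta)=\begin{pmatrix}a&&&\\&b&1&\\&1&b&\\&&&a\end{pmatrix},\qquad M(\theta)=\varkappa(\theta)^{-L}R_{0L}(\theta)\cdots R_{01}(\theta).$$
Here $0$ labels an auxiliary copy of $\mathbb C^2$. The auxiliary entries $M_{\alpha\beta}$, with $\alpha,\beta=\pm$, act on $(\mathbb C^2)^{\otimes L}$. The number $M_{\alpha\beta}(\omega,\omega')$ is the normalised weight of a row of vertices with horizontal increments $\omega$ below and $\omega'$ above. Its upward increment is $\beta$ at the left end and $\alpha$ at the right end. For real $\phi$, put
$$T_\phi=e^{\mathrm i\phi}M_{++}+e^{-\mathrm i\phi}M_{--},\qquad T=T_0,\qquad J=M_{++}-M_{--}=-\mathrm iT_{\pi/2}.$$

Let $\mathcal R$ reverse the order of the sites and flip all their signs. Inspection of $R$ gives
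$$M_{\alpha\beta}(\theta)^*=M_{-\alpha,-\beta}(\pi-\bar\theta),\qquad \mathcal RM_{\alpha\beta}(\theta)\mathcal R=M_{\beta\alpha}(\pi-\theta).\tag{1}$$
For real $t$, the matrix $R(\mathrm it)/\varkappa(\mathrm it)$ is unitary. By (1) and Phragmén–Lindelöf, $\|M_{\alpha\beta}\|\le1$ on $S$.

With two auxiliary spaces, the Yang–Baxter equation reads
$$R_{00'}(\theta-\theta')M_0(\theta)M_{0'}(\theta')=M_{0'}(\theta')M_0(\theta)R_{00'}(\theta-\theta').\tag{2}$$
Hence, for fixed $\phi$, the $T_\phi(\theta)$ commute. They are normal, since $T_\phi(\theta)^*=T_\phi(\pi-\bar\theta)$. With primes denoting the argument $\theta'$, the entries of (2) give $[M_{\alpha\alpha},M'_{\alpha\alpha}]=0$ and
$$s(\theta-\theta')[M_{++},M'_{--}]=M'_{-+}M_{+-}-M_{-+}M'_{+-}.$$
Therefore, uniformly in $L$,
$$\|[X(\theta),Y(\theta')]\|\le Ce^{-\gamma|\operatorname{Im}(\theta-\theta')|}\qquad(X,Y\in\{T,J\},\ \theta,\theta'\in S).\tag{3}$$

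**Lemma 3.** *As $L\to\infty$ through all integers, in operator norm and locally uniformly on $|\operatorname{Re}\theta|<\theta_1$,*
$$M_{\alpha\beta}(\theta)\,M_{-\alpha',-\beta'}(\theta+\pi)=\mathbf 1_{\alpha=\alpha'}\,G_{\beta\beta'}(\theta)+o(1).$$
*The operators $G_{\beta\beta'}$ are holomorphic and locally bounded uniformly in $L$, and $G_{++}+G_{--}=1$. In particular,*
$$T_\phi(\theta)T_\phi(\theta+\pi)=1+o(1).\tag{4}$$

*Proof.* Put $d=s(\pi+\theta)$, so that $ad=1-b^2$ and $a-d=2\Delta b$. The products in question are the auxiliary entries of $P_L\cdots P_1$, where $P_j=R_{0j}(\theta)R_{0'j}(\theta+\pi)/ad$.

Direct multiplication shows that $P_j$ fixes the auxiliary vector $v=|{+-}\rangle+|{-+}\rangle$. On the quotient by $v$, with basis $|{++}\rangle,|{+-}\rangle,|{--}\rangle$, it acts as $b/ad$ times a direct sum of the blocks
$$(-a),\quad(-a),\quad\begin{pmatrix}d&1\\2\Delta&-b\end{pmatrix},\quad\begin{pmatrix}d&-1\\-2\Delta&-b\end{pmatrix}.$$
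If $\Delta\neq0$, rescaling $|{+-}\rangle$ makes both $2\times2$ blocks symmetric, with off-diagonal entries $\pm\sqrt{2\Delta}$.

For $\Delta\le0$ consider the line $\operatorname{Re}\theta=-\theta_1$, on which $d=-\bar b$. For $\Delta>0$ consider the line $\operatorname{Re}\theta=\theta_1$, on which $d=\bar b$. In both cases $|a|^2=|b|^2+2|\Delta|$ on this line. So the quotient of $P_j$ is unitary there if $\Delta\ne0$. If $\Delta=0$, it is block triangular with two unitary diagonal blocks.

The quotient of $P_L\cdots P_1$ thus has norm at most $CL$ on this line. By (1), adjoints carry its entries at $\theta$ to its entries at $-\bar\theta$, so the same bound holds on the opposite line. It is bounded and holomorphic between the lines, and it vanishes to order $L$ at $0$. By the maximum principle its norm is at most
$$CL\,|\tan(\pi\theta/4\theta_1)|^L .$$

So every column of $P_L\cdots P_1$ is asymptotically an operator multiple of $v$. This is the stated expansion, with $G_{\beta\beta'}=M_{+\beta}(\theta)M_{-,-\beta'}(\theta+\pi)$. The identity $G_{++}+G_{--}=1$ holds because $v$ is fixed. Finally, the off-diagonal block of the triangular product is a sum over $j$ of a bounded one-site term times the quotient of $P_{j-1}\cdots P_1$. It is therefore locally bounded. ∎

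## 3. The infinite-volume operators

Fix a free ultrafilter on a sequence of even $L$ defining $\mathbb P$. Let $\mathcal K$ be the Hilbert-space ultraproduct of the spaces $(\mathbb C^2)^{\otimes L}$, and let $\Omega=(\Omega_L)$. From now on $M,T_\phi,J,G$ denote the induced operators on $\mathcal K$. They are holomorphic in the interiors of their domains, and errors $o(1)$ become zero. This one construction serves all choices of row angles.

Let $\mathcal X$ be the set of functions $\rho$, holomorphic near $S$, such that:

- $|\rho|\le1$ on $S$ and $|\rho|=1$ on $\partial S$;
- $\rho(\pi-\bar\theta)=\overline{\rho(\theta)}$;
- all zeros in $S$ have real part in $[\theta_1,\pi-\theta_1]$.

Call a function on $S$ *null* if it vanishes in the interior.

**Proposition 4.**

1. *For fixed $\phi$, every point of the joint spectrum of $(T_\phi(\theta))_{\theta\in S}$ is null or belongs to $\mathcal X$. The $T_\phi(\theta)$ are contractions, and are unitary on $\partial S$.*
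2. *$T(\theta)\Omega=\Omega$ for all $\theta\in S$.*
3. *Let $\mathcal H$ be the spectral subspace of $T$ corresponding to $\mathcal X$. Every $M_{\alpha\beta}(\theta)$ preserves $\mathcal H$ and is strongly continuous there in $\theta\in S$.*

*Proof.* (1) Unitarity follows from (1) and (4). On any countable subset of $S$, a spectral point $\rho$ is a limit of finite-volume joint eigenvalues $\rho_L$. These are bounded by $2$ on $S$. Suppose $\rho$ is not null.

Let $D$ be a closed disc centred on the imaginary axis and contained in $|\operatorname{Re}\theta|<\theta_1$. By (4), $\rho_L(\theta)\overline{\rho_L(-\bar\theta)}\to1$ on $D$. Hence
$$v_L(\theta)=\log|\rho_L(\theta)/\rho_L(-\bar\theta)|=2\log|\rho_L(\theta)|+o(1)$$
is harmonic and odd under reflection in the axis. It is bounded above on the right half of $D$. It is bounded below at any interior point $\theta_0$ of that half where $\rho(\theta_0)\ne0$.

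On a smaller disc, the Poisson kernel for odd functions is dominated by a multiple of the kernel at $\theta_0$. So $v_L$ is locally bounded. The other boundary line is symmetric. A subsequence of $\rho_L$ thus converges locally uniformly near $S$, with no zeros within distance $\theta_1$ of $\partial S$. By Phragmén–Lindelöf the limit lies in $\mathcal X$. The countable set may include any given point, so the limit equals $\rho$ on $S$.

(2) Let $\rho_L$ be the eigenvalue of $T$ on $\Omega_L$. By the argument above and the maximum principle, it suffices to show that $\rho_L(\pi/2)\ge1$.

On the isotropic $L\times L'$ torus with even sides, let $Z_m$ be the weight of configurations with horizontal height gain $m$. Computed by columns, $\sum_mZ_me^{\mathrm i\phi m}$ is the trace of the $L$-th power of a Hermitian twisted transfer matrix. It is therefore nonnegative, which gives $Z_m\le Z_0$. Hence
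$$(L+1)Z_0\ge\sum_m Z_m\ge\Lambda_{L'}^L,$$
where $\Lambda_{L'}$ is the largest unnormalised eigenvalue at width $L'$. Take $L'$-th roots, let $L'\to\infty$, and use Input B.

(3) Lemma 3 gives $M_{\alpha\beta}(\theta)=G_{\beta\alpha}(\theta)T(\theta)$ for $0\le\operatorname{Re}\theta<\theta_1$. By analyticity, $\mathcal H^\perp$ is then the common kernel of all $M_{\alpha\beta}(\theta)$ with $\theta$ in the interior of $S$. By (2), applied with generic $\theta$, every $M_{\alpha\beta}(\theta')$ preserves this kernel. By (1) it also preserves $\mathcal H$.

On $\mathcal H$, $T$ is strongly continuous by dominated convergence. So $M_{\alpha\beta}=G_{\beta\alpha}T$ is strongly continuous up to the left boundary. Conjugation by $\mathcal R$ handles the right boundary. ∎

The matrices $T(0)$ and $T(\pi)$ move the marked column one step right and left. The matrices $J(0)$ and $J(\pi)$ also record the increment of that step. Consider a lattice path with steps right, up or left, with embedded directions $\vartheta_j\in[0,\pi]$ and height increments $\tau_j$. Proposition 4(2) gives
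$$\mathbb E\,e^{\mathrm i\sum_j\phi_j\tau_j}=\langle\Omega,T_{\phi_1}(\vartheta_1)\cdots T_{\phi_n}(\vartheta_n)\Omega\rangle.\tag{5}$$

Let $\Pi_0$ be the projection onto the vectors fixed by all $T(\theta)$.

**Lemma 5 (rotation).** *The operator $\Pi_0M_{\alpha_1\beta_1}(\vartheta_1)\cdots M_{\alpha_n\beta_n}(\vartheta_n)\Pi_0$ is unchanged when the same complex number is added to all the angles, provided they stay in $S$.*

*Proof.* First take all $\vartheta_j$ imaginary. Let $\mathbf M=M^{(1)}(\vartheta_1)\cdots M^{(n)}(\vartheta_n)$, a unitary with $n$ auxiliary spaces. We claim that, for every matrix $X$ on the auxiliary spaces, $\mathbf MX\mathbf M^*$ acts trivially on them.

By Lemma 3 and (1), conjugation by the monodromy of a long block of sites turns a matrix on its auxiliary space into an operator on that block alone, up to $o(1)$. Split the sites into $n$ consecutive blocks whose lengths tend to infinity.

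Suppose that, after conjugation by $M^{(n)},\dots,M^{(j+1)}$, the operator acts only on auxiliary spaces $1,\dots,j$ and on the first $n-j$ blocks. Conjugate by $M^{(j)}$ one block at a time. The first $n-j$ blocks do not enlarge the support. The next block removes auxiliary space $j$ from it. The remaining blocks commute with the result. This proves the claim by induction.

For multi-indices $\alpha,\beta$, write $\mathbf M|\beta\rangle\langle\alpha|\mathbf M^*=1\otimes\mathbf G_{\beta\alpha}$. Then $\mathbf G_{\beta\alpha}^*=\mathbf G_{\alpha\beta}$ and
$$\mathbf M_{\alpha\beta}\Big(\prod_jT(\vartheta_j)\Big)^*=\sum_{\alpha'}\mathbf M_{\alpha\beta}\mathbf M_{\alpha'\alpha'}^*=\mathbf G_{\beta\alpha}.$$
So, for $\psi=\Pi_0\psi$, the matrix $\mathcal D_{\alpha\beta}(\vartheta)=\langle\psi,\mathbf M_{\alpha\beta}\psi\rangle$ is Hermitian. By (1), it is also Hermitian when all angles have real part $\pi$.

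For imaginary $\vartheta$, the function $t\mapsto\mathcal D(\vartheta+t)$ is thus bounded and continuous on $S$, holomorphic inside, and Hermitian on $\partial S$. By Schwarz reflection and Liouville's theorem it is constant. Uniqueness of boundary values, applied one variable at a time, extends the identity $\mathcal D(\vartheta+t)=\mathcal D(\vartheta)$ to all admissible angles. Polarisation in $\psi$ finishes the proof. ∎

The proof shows that $\Pi_0J(\theta)\Pi_0$ is constant and self-adjoint. Since $J(\theta)^*=-J(\pi-\bar\theta)$, it vanishes.

We next describe the elements of $\mathcal X$. Put
$$w=e^{\mathrm i\theta},\qquad r_j=\rho(\tfrac\pi2+\mathrm ij)\in[-1,1]\quad(j\in\mathbb Z),\qquad\mathcal E=-\log|r_0|.$$
In the variable $w$, the function $\rho$ is inner in the upper half-plane and holomorphic across $\mathbb R\setminus\{0\}$. Its canonical factorisation is
$$\rho=\chi_0\,e^{\mathrm iAw-\mathrm iA'/w}\prod_{|w_l|\ge1}\frac{1-w/w_l}{1-w/\bar w_l}\prod_{|w_l|<1}\frac{1-w_l/w}{1-\bar w_l/w},$$
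with $|\chi_0|=1$ and $A,A'\ge0$. The zeros are symmetric under $w\mapsto-\bar w$, and their arguments lie in $[\theta_1,\pi-\theta_1]$. Evaluating at $w=\mathrm i$ gives
$$A+A'+\sum_l\min(|w_l|,|w_l|^{-1})\le C\mathcal E.\tag{6}$$

**Lemma 6.** *There are $c_0,c_1\in(0,1)$ such that the following hold for all $\rho\in\mathcal X$.*

*(a) $|\rho(\theta)|\le e^{-c\min(\mathcal E,1)}$ for $\theta\in[\theta_*/2,\pi-\theta_*/2]$.*

*(b) If $\mathcal E\le c_0$, then $\rho=\operatorname{sgn}(r_0)e^{\ell}$ on the annulus $e^{|\operatorname{Im}\theta|}\le3c_0/\mathcal E$. Here $\ell$ is an odd holomorphic function of $w$, and $|\ell|\le C\mathcal Ee^{|\operatorname{Im}\theta|}\le\frac1{10}$.*

*(c) If $\rho$ has a zero with $|\operatorname{Im}\theta-j|\le1$, then $|r_j|<1-c_1$.*

*(d) If $B\in\mathbb N$ and $|r_j|\ge1-c_1$ for all $|j|\le B$, then $\mathcal E\le Ce^{-B}\log(1/|r_Br_{-B}|)$.*

*Proof.* Parts (a) and (c) are the Schwarz–Pick lemma.

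For (b), use (6) and sum the principal logarithms of the nonconstant factors. The symmetry of the zeros makes this sum odd. Then $\rho(0)\rho(\pi)=1$ forces $\chi_0=\pm1$.

For (d), part (c) shows that every zero has $|w_l|\ge e^{B+1}$ or $|w_l|\le e^{-B-1}$. At $w=\mathrm iy$ with $1\le y\le e^B$, a large zero contributes an amount comparable to $y/|w_l|$ to $-\log|\rho|$. The factor $e^{\mathrm iAw}$ contributes $Ay$. Compare $y=1$ with $y=e^B$, and treat the other factors symmetrically. ∎

## 4. Proof of Theorem 2

Join the two faces by a monotone path of $n$ steps with no downward step. By (5) and Lemma 5, we may rotate all its angles by $\pm\theta_*/2$ and assume that
$$\vartheta_j\in[\theta_*/2,\pi-\theta_*/2].\tag{7}$$
Put $Z=\sum_je^{\mathrm i\vartheta_j}$ and $W(\rho)=\prod_j\rho(\vartheta_j)$. Then $|Z|=r$ and $\operatorname{Im}Z\ge cn$.

**A spectral formula.** Differentiate $[T_\phi(\theta),T_\phi(\theta')]=0$ at $\phi=0$ and apply the result to $\Omega$. This gives
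$$(1-T(\theta'))J(\theta)\Omega=(1-T(\theta))J(\theta')\Omega .$$
Also $\Pi_0J(\theta)\Omega=0$. Define $\mu$ on $\mathcal X\setminus\{1\}$ as $(1-r_0)^{-2}$ times the spectral measure of $J(\pi/2)\Omega$. Then $J(\theta)\Omega$ corresponds to the function $1-\rho(\theta)$ in $L^2(\mu)$, and
$$\Big\langle\Omega,J(\theta)\prod_lT(\theta_l'')\,J(\theta')\Omega\Big\rangle=-\int(1-\rho(\theta))\prod_l\rho(\theta_l'')\,(1-\rho(\theta'))\,d\mu.\tag{8}$$
These moments determine $\mu$, because the monomials are closed under conjugation. By Lemma 5, $\mu$ is therefore invariant under $\rho\mapsto\rho(\cdot+\mathrm it)$, that is, under dilations of $w$.

On $\partial S$ the operator $J$ is unitary, so
$$1=\int|1-\rho(\theta)|^2d\mu=2\int\operatorname{Re}(1-\rho(\theta))\,d\mu.$$
By the Poisson formula and Tonelli's theorem, the last expression equals $1$ throughout $S$. With $\rho_j=\rho(\vartheta_j)$, we have
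$$\sum_{j<l}(1-\rho_j)\rho_{j+1}\cdots\rho_{l-1}(1-\rho_l)=\sum_j(1-\rho_j)-(1-W).$$
So (5) and (8) show that the variance equals
$$V=2\int\operatorname{Re}(1-W)\,d\mu.\tag{9}$$

**The structure of $\mu$.** By (3),
$$\int(1-r_j)^2(1-r_l)^2d\mu=\big\|[T(\tfrac\pi2+\mathrm ij),J(\tfrac\pi2+\mathrm il)]\Omega\big\|^2\le Ce^{-2\gamma|j-l|}.\tag{10}$$
Taking $l=0$ and summing over $j$ shows that $r_j\to1$ as $j\to\pm\infty$, almost everywhere. By Lemma 6(c) and the factorisation, almost every $\rho$ is then a finite Blaschke product equal to $1$ at $w=0$ and $w=\infty$.

Define
$$p_+=\sum_l\frac{2\operatorname{Im}w_l}{|w_l|^2}\asymp\sum_l|w_l|^{-1},\qquad p_-=\sum_l2\operatorname{Im}w_l\asymp\sum_l|w_l|.$$
For a small constant $p_0$, the sets $\mathcal X_\pm=\{p_\pm\le p_0\}$ are disjoint. On $\mathcal X_\pm$, oddness gives
$$\log\rho=\pm\mathrm ip_\pm w^{\pm1}+O(p_\pm^3)\qquad(|w|=1).$$
In particular $1-r_0\asymp p_\pm$ there, so $\mu(p_0/2\le p_\pm\le p_0)<\infty$. By dilation invariance, the image of $\mu$ under $p_\pm$ is $A_\pm\,dp/p$ for finite constants $A_\pm$.

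Let $\mathcal X_0$ be the complement of $\mathcal X_+\cup\mathcal X_-$. Suppose $\rho\in\mathcal X_0$ and $\mathcal E\le\epsilon$, with $\epsilon$ small. By (6), $\rho$ has both a zero with $|w_l|\le C\epsilon$ and a zero with $|w_l|\ge c/\epsilon$. Lemma 6(c) and (10) give
$$\mu(\mathcal X_0\cap\{\mathcal E\le\epsilon\})\le C\sum_{j,l\ge\log(c/\epsilon)}e^{-2\gamma(j+l)}\le C\epsilon^{4\gamma}.$$
Since $\mu(\mathcal E>\epsilon)<\infty$, we also have $\mu(\mathcal X_0)<\infty$.

**Asymptotics.** By Lemma 6(a), the set $\mathcal X_0$ contributes $2\mu(\mathcal X_0)+O(n^{-4\gamma})$ to (9). On $\mathcal X_+$ we have $|W-e^{\mathrm ip_+Z}|\le Cnp_+^3e^{-cnp_+}$. Its contribution is therefore
$$2A_+\operatorname{Re}\int_0^{p_0}(1-e^{\mathrm ipZ})\frac{dp}p+O(n^{-2})=2A_+\big(\log(p_0r)+\gamma_{\rm Euler}\big)+O(n^{-2}).$$
The set $\mathcal X_-$ is treated in the same way. Thus
$$V=2(A_++A_-)\log r+C'+O(r^{-\min(2,4\gamma)}).$$

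The constants do not depend on the row angles, so they may be read from the isotropic model. Covariances of increments are linear combinations of variances, so Input A with $k=2$ gives $2(A_++A_-)=\sigma^2/\pi$. Since the isotropic limit is unique, $C'$ depends only on $\Delta$. ∎

## 5. Higher moments

**Lemma 7.** *For all $p<\infty$ and $\varepsilon>0$, $\|h(u)-h(u')\|_p\le C_{p,\varepsilon}|u-u'|^{3\varepsilon}$.*

*Proof.* Keep (7) and $W$. Take $\varepsilon$ small and $n$ large, and fix $K$. Constants may depend on $\varepsilon$ and $K$. We construct a polynomial $\mathcal P$ in the $r_j$, of degree at most $Cn^{3\varepsilon}$, such that $|\mathcal P-W|\le Cn^{-K}$ on $\mathcal X$ and on null functions.

This suffices. By (5) and Proposition 4(1), the characteristic function of $h(u)-h(u')$ is then within $Cn^{-K}$ of $\langle\Omega,\mathcal P(T_\phi)\Omega\rangle$. The latter is a trigonometric polynomial in $\phi$ of degree at most $Cn^{3\varepsilon}$. So every value of larger modulus has probability at most $Cn^{-K}$, while $|h(u)-h(u')|\le n$.

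Put $B=\lfloor(1-2\varepsilon)\log n\rfloor$ and $\xi=\frac1{2B+1}\sum_{|j|\le B}(1-r_j^2)$. Lemma 6 gives two facts.

- If $\xi\ge n^{-\varepsilon}$, then $\mathcal Ee^B\ge cn^{-\varepsilon}$ by (b), and so $|W|\le e^{-cn^\varepsilon}$ by (a).
- If $\xi\le2n^{-\varepsilon}$, then $\mathcal Ee^B\le n^{-\varepsilon/2}$ by (d).

In the second case write $\ell=\sum_{m\text{ odd}}\ell_mw^m$, where $|\ell_m|\le(C\mathcal E)^{|m|}$. Fix an integer $q\ge(K+1)/\varepsilon$. Dropping the terms with $|m|>2q$ costs $O(n^{-K-1})$ on $|\operatorname{Im}\theta|\le B$.

Consider the linear map from the $2q$ remaining numbers $\ell_me^{|m|B}$ to the values of the truncated series at $\frac\pi2+\mathrm ij$, for $j\in I=\{B-q<|j|\le B\}$. As $B\to\infty$ it converges to a direct sum of two invertible matrices of Vandermonde type. Since $\ell(\frac\pi2+\mathrm ij)=\log|r_j|$, we obtain
$$\sum_{l=1}^n\ell(\vartheta_l)=H+O(n^{-K}),\qquad H=\sum_{j\in I}t_j\log|r_j|.$$
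The coefficients $t_j$ do not depend on $\rho$, and $|t_j|\le Cne^{-B}\le Cn^{2\varepsilon}$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. By the two facts above,
$$F=\chi(n^\varepsilon\xi)\,\chi(\operatorname{Re}H)\,\operatorname{sgn}(r_B)^n\,e^H\prod_{j\in I}\chi\big(4(1-r_j^2)\big)$$
is within $Cn^{-K}$ of $W$. As a function of the $2q+1$ variables $\xi,(r_j)_{j\in I}$ on a cube, $F$ is smooth, with $m$-th derivatives $O(n^{2\varepsilon m})$. Jackson's theorem gives a polynomial of degree $O(n^{3\varepsilon})$ within $O(n^{-\varepsilon m})$ of $F$. Take $m\ge K/\varepsilon$, and recall that $\xi$ is quadratic in the $r_j$. ∎

## 6. Comparing two scales

Fix $k\ge2$, and put
$$\lambda=\frac{\gamma^2}{8k},\qquad\eta=\frac{\lambda}{4k+8}=10\nu .$$
An *$N$-configuration* is a list $\mathbf z=(d_1,g_1,d_2,\dots,g_{k-1},d_k)$ with
$$d_j\in\mathbb R,\qquad g_j\in\mathbb C,\qquad |d_j|,|g_j|\le N,\qquad\operatorname{Im}g_j\ge N^{1-\eta}.$$
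A *realisation* of such a list is a choice of row angles and of faces $u_j,u_j'$, with $u_j$ and $u_j'$ in the same row. We require $z_j'-z_j$ and $z_{j+1}-z_j'$ to be within $2$ of $d_j$ and $g_j$.

**Proposition 8.** *Let $\mathbf z$ be an $N$-configuration with $N$ large. The correlations $\Phi$ of all realisations of $\mathbf z$ and of $e\mathbf z$ lie within $CN^{-\lambda/2}$ of one another.*

*Proof.* A *block* is a product $W=\prod_lT(\vartheta_l)$ with angles in $S$. Let $\dot W$ be the sum of the products obtained by replacing one $T$ by $J$. By (5), the correlation of a realisation has the form
$$\langle\Omega,\dot W_1U_1\dot W_2\cdots U_{k-1}\dot W_k\Omega\rangle.\tag{11}$$
Here the block $W_j$ follows the row from $u_j$ to $u_j'$, and the block $U_j$ follows a monotone path from $u_j'$ to $u_{j+1}$.

Say that a block *represents* $g\in\mathbb C$ if
$$\sum_le^{|\operatorname{Im}\vartheta_l|}\le CN,\qquad\max_le^{|\operatorname{Im}\vartheta_l|}+\Big|\sum_le^{\mathrm i\vartheta_l}-g\Big|+\Big|\sum_le^{-\mathrm i\vartheta_l}-\bar g\Big|\le CN^{1-\lambda}.$$
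The blocks of a realisation represent the entries of its list.

Put $\epsilon=N^{2\eta-1}$, and let $\Pi_\pm$ be the spectral projections of $T$ onto $\{\mathcal E\le\epsilon,\ \pm r_0>0\}$. To *compress* (11) means to replace each $U_j$ by $\Pi_+U_j$.

**Step 1: up to $O(N^{-\lambda/2})$, the compressed expression depends only on the numbers represented.** For either sign, consider on $\Pi_\pm\mathcal H\oplus\Pi_\pm\mathcal H$ the operator
$$\widehat T(\theta)=\pm\begin{pmatrix}\Pi_\pm T(\theta)&\Pi_\pm J(\theta)\Pi_\pm\\0&\Pi_\pm T(\theta)\end{pmatrix}.$$
Differentiating the commutation and inversion relations in $\phi$ shows that these operators commute, and that $\widehat T(\mathrm it)\widehat T(\pi+\mathrm it)=1$.

For $e^{|\operatorname{Im}\theta|}\le3c_0/\epsilon$, Lemma 6(b) puts the diagonal entries within $\frac18$ of the identity. The off-diagonal entry has norm at most $1$. So the power series for $\log\widehat T$ converges and is bounded. It satisfies $\log\widehat T(\pi+\mathrm it)=-\log\widehat T(\mathrm it)$.

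By strong continuity and Morera's theorem, $\log\widehat T$ extends to an odd holomorphic function of $w$ on this annulus. For $e^{|\operatorname{Im}\theta|}\le c_0/\epsilon$, Cauchy's estimates give
$$\log\widehat T(\theta)=wQ+w^{-1}Q'+O\big((\epsilon e^{|\operatorname{Im}\theta|})^3\big),\qquad\|Q\|,\|Q'\|\le C\epsilon.\tag{12}$$
In particular $\|\Pi_\pm J(\theta)\Pi_\pm\|\le C\epsilon e^{|\operatorname{Im}\theta|}$. Every representing block therefore satisfies
$$\|\Pi_\pm\dot W\Pi_\pm\|\le CN^{2\eta}.\tag{13}$$

For the sign $+$, the product $\widehat W=\prod_l\widehat T(\vartheta_l)$ has entries $\Pi_+W$ and $\Pi_+\dot W\Pi_+$. If $W$ and $W'$ represent the same number, then commutativity and (12) give $\widehat W'=\widehat We^X$, where
$$\|X\|\le C(\epsilon N^{1-\lambda}+\epsilon^3N^{3-2\lambda})\le CN^{2\eta-\lambda}.$$
Hence $\|\widehat W-\widehat W'\|\le CN^{4\eta-\lambda}$. By (13), replacing the blocks one at a time changes the compressed expression by at most $CN^{(2k+4)\eta-\lambda}=CN^{-\lambda/2}$.

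**Step 2: realisations can be compressed.** By Lemma 6(a), $\|(1-\Pi_+-\Pi_-)U_j\|\le e^{-cN^\eta}$, while $\|\dot W_j\|\le CN$. So it remains to remove the terms involving $\Pi_-$. Since $\Pi_+\Omega=\Omega$, each of them contains a factor $X=\Pi_-\dot W\Pi_+$.

Put $Y=\Pi_-J(\frac\pi2)\Pi_+$. Choose an integer $j$ with $c_0/\epsilon\le e^j\le3c_0/\epsilon$. On the range of $\Pi_\pm$, both $T(\frac\pi2+\mathrm ij)$ and $T(\frac\pi2)$ are within $\frac18$ of $\pm1$. By (3),
$$\|Y\|\le\|[T(\tfrac\pi2+\mathrm ij),Y]\|\le C\epsilon^\gamma .$$
The differentiated commutation relation is $[T(\frac\pi2),\dot W]=[W,J(\frac\pi2)]$. It gives
$$\|X\|\le\|[T(\tfrac\pi2),X]\|=\|[W,Y]\|\le C\epsilon^\gamma .$$
With (13), the total error is at most $CN^{2k\eta}\epsilon^\gamma\le CN^{-\lambda/2}$.

**Step 3: short words with complex angles can be compressed.** Put
$$B=\lfloor(1-\lambda)\log N\rfloor,\qquad B'=\lfloor(1-\gamma/2)\log N\rfloor,\qquad T[\alpha,t]=T(\alpha+\mathrm it)T(\alpha-\mathrm it).$$
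For $\iota\in\{0,1\}$, define new blocks
$$W_j=T[\arg d_j,B+\iota]^{\lfloor|d_j|e^{-B}\rfloor},$$
$$U_j=T[\arg\operatorname{Re}g_j,B'+\iota]^{\lfloor|\operatorname{Re}g_j|e^{-B'}\rfloor}\;T[\tfrac\pi2,B'+\iota]^{\lfloor e^{-B'}\operatorname{Im}g_j\rfloor},$$
where the argument of a real number is $0$ or $\pi$. A factor $T[\alpha,t]$ contributes $2e^{\pm\mathrm i\alpha}\cosh t$ to $\sum_le^{\pm\mathrm i\vartheta_l}$. So these blocks represent the entries of $e^\iota\mathbf z$. Let $F_\iota$ be the value of (11) for them.

Expand each $\dot W_j$. This writes $F_\iota$ as a sum over at most $CN^{k\lambda}$ words. Each word is a product of at most $CN^{\gamma/2}$ contractions. Exactly $k$ of its letters are $J$'s, and their angles have imaginary part $\pm(B+\iota)$.

Let $Y$ be a final segment of such a word. For $|l|\le B'+\iota$, (3) gives
$$\|(1-T(\tfrac\pi2+\mathrm il))Y\Omega\|=\|[T(\tfrac\pi2+\mathrm il),Y]\Omega\|\le Ce^{-\gamma(B-|l|)}.\tag{14}$$
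So $Y\Omega$ lies within $Ce^{-\gamma(B-B')}$ of the spectral subspace on which $r_l\ge1-c_1$ for all $|l|\le B'+\iota$. On that subspace $r_0>0$, and Lemma 6(d) bounds the spectral value of $U_j$ in modulus by $\exp(-cN^{1-\eta}\mathcal E)$. Hence
$$\|(1-\Pi_+)U_jY\Omega\|\le CN^{-\gamma(\gamma/2-\lambda)}.$$
Insert the projections from left to right and sum over the words. Compression changes $F_\iota$ by at most $CN^{k\lambda+\gamma\lambda-\gamma^2/2}\le CN^{-\gamma^2/4}$.

By Steps 1–3, every realisation of $e^\iota\mathbf z$ has $\Phi=F_\iota+O(N^{-\lambda/2})$.

**Step 4: $F_0$ and $F_1$ are close.** Reorder each word as $Y_+Y_-$, where $Y_\pm$ contains the letters with $\pm\operatorname{Im}\vartheta>0$ in their original order. Only exchanges involving a $J$ cost anything. There are at most $CN^{\gamma/2}$ of these, and by (3) each costs at most $Ce^{-2\gamma B'}\le CN^{-\gamma}$.

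As in (14), $Y_-\Omega$ lies within $Ce^{-\gamma B}$ of the spectral subspace on which $r_l\ge1-c_1$ for all $l\ge0$. The same holds for $Y_+^*\Omega$ with $l\le0$. By Lemma 6(d), the two conditions together force $\rho\equiv1$. Each word therefore has expectation
$$\langle\Omega,Y_+\Pi_0Y_-\Omega\rangle+O(N^{-\gamma/2}).$$

Passing from $\iota=0$ to $\iota=1$ adds $\mathrm i$ to every angle of $Y_+$ and $-\mathrm i$ to every angle of $Y_-$. By Lemma 5, neither $\Pi_0Y_+\Pi_0$ nor $\Pi_0Y_-\Pi_0$ changes. So $|F_0-F_1|\le CN^{k\lambda-\gamma/2}\le CN^{-\lambda/2}$. ∎

The list $e^m\mathbf z$ is an $e^mN$-configuration. Apply Proposition 8 for every $m\ge0$, using isotropic realisations for $m\geq1$. The errors form a geometric series. By Input A and the scale invariance of $\Psi$, the correlations tend to $\Psi$. So, for arbitrary row angles and horizontal pairs whose displacements form an $N$-configuration,
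$$|\Phi-\Psi|\le CN^{-\lambda/2}.\tag{15}$$

## 7. Proof of Theorem 1

Throughout, $n$ is large.

### 7.1 Separated ordinates

Put $m=\lceil n^{1+\eta/4}\rceil$ and
$$\tilde h(u)=\frac1m\sum_{j=1}^m\big(h(u)-h(u+(j,0))\big).$$
This is an average of horizontal increments in the row of $u$.

Let $u,u'$ be at distance $O(n)$. The difference between $h(u')-h(u)$ and $\tilde h(u')-\tilde h(u)$ is the average of $m$ horizontal translates of $h(u')-h(u)$. By Theorem 2, two translates at distance $t\le Cn$ have covariance $O(\log n)$. For larger $t$ the covariance is $O(n^2t^{-2}+t^{-\min(2,4\gamma)})$. So this average has $L^2$ norm at most $n^{-\eta/8+o(1)}$.

By Lemma 7 and Hölder's inequality, for all faces within distance $O(n)$ of one another,
$$\Phi=\mathbb E\prod_j\big(\tilde h(u_j')-\tilde h(u_j)\big)+O(n^{-\eta/8+o(1)}).\tag{16}$$

Now suppose that the ordinates of faces from different pairs differ by at least $n^{1-\eta/4}$. Consider the symmetric multilinear form
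$$\mathcal W(X_1,\dots,X_k)=\mathbb E\prod_jX_j-\sum_{\text{pairings}}\prod_{\{j,l\}}\mathbb EX_jX_l .$$
Its value on the variables $\tilde h(u_j')-\tilde h(u_j)$ is a signed sum of $2^k$ averages of its values on horizontal increments. Ordered by height, those increments form $3m$-configurations. By (15) and Theorem 2, each such value is $O(n^{-\lambda/2})$.

Apply (16) to the product and to each covariance, and use Theorem 2 once more. We obtain
$$|\Phi-\Psi|\le n^{-\eta/8+o(1)}.\tag{17}$$
Since $\nu=\eta/10$, this proves the second assertion of (a).

### 7.2 All configurations in the homogeneous case

**Lemma 9.** *A homogeneous plane state is invariant under $(x,y)\mapsto(y,x)$.*

*Proof.* Consider the square of faces $[0,n]^2$. Let $\beta$ list the increments along its bottom and then its right side. Let $\alpha$ list those along its left and then its top side. Write $Z_{\beta\alpha}$ for the total weight of its $n^2$ vertices, and $O_{\alpha\beta}$ for the limiting normalised weight of the exterior. A configuration in the square has probability $O_{\alpha\beta}$ times its weight.

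The reflection preserves vertex weights and exchanges $\alpha$ and $\beta$. So $Z=Z^{\mathsf T}$, and by translation invariance it suffices to prove $O=O^{\mathsf T}$.

Take $\psi=\Omega$ in the matrix $\mathcal D$ of Lemma 5. For the angles of a lattice path, $\mathcal D$ is the normalised weight of the cylinder slit along that path. Its row index gives the increments on the left bank, and its column index those on the right bank. With exponents denoting repetition,
$$\mathcal D(0^n,\theta^n)=ZO,\qquad\mathcal D(\theta^n,0^n)=OZ.$$
Lemma 5, followed by (1) and $\mathcal R\Omega=\Omega$, gives
$$\mathcal D(\theta^n,0^n)=\mathcal D(\pi^n,(\pi-\theta)^n)=\mathcal D(0^n,\theta^n)^{\mathsf T}.$$
Thus $OZ=O^{\mathsf T}Z$.

The matrix $Z$ is a product of one-vertex matrices, so it is invertible unless $s(\theta)=1$. Each entry of $\varkappa^{n^2}O$ is a matrix element of a product of monodromy entries on $L-n$ sites, tensored with a matrix unit on the other $n$ sites. So $O$ is holomorphic in $\theta$, and the exceptional value follows by continuity. ∎

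Let $X$ and $Y$ be local functions of the increments below and above a horizontal strip of height $t$. Let $Y_q$ be the horizontal translate of $Y$ by an even integer $q$. Conditioning on the two boundary rows gives
$$\mathbb E[XY_q]=\langle\psi_X,T(\theta)^tT(0)^q\psi_Y\rangle,\qquad\|\psi_X\|\le\|X\|_2,\quad\|\psi_Y\|\le\|Y\|_2.$$
By Lemma 6(a,b), $\|T(\theta)^t(T(0)^q-1)\|\le C|q|/t$.

Suppose the strip contains none of the $2k$ faces, and translate those above it by $q$, with $|q|\le n$. Apply the last bound to each term in the expansion of (16), using Lemma 7. The correlation $\Phi$ changes by at most
$$n^{o(1)}\big(|q|/t+n^{-\eta/8}\big).\tag{18}$$
By Lemma 9, the same bound holds for vertical translations across a vertical strip.

Now suppose that faces from different pairs are at distance at least $n^{1-\nu}$. Sort the faces by abscissa, and cut at every gap of width at least $t=n^{1-\eta/8}$. Each cluster has width at most $2kt$. Within a cluster, faces from different pairs thus have ordinates at least $n^{1-\nu}/2$ apart.

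Go through the gaps from left to right. At each gap, translate everything to its right vertically by an even amount $O(n^{1-\eta/4})$. Choose this amount so that the ordinates in the next cluster are at least $n^{1-\eta/4}$ from all earlier ones.

By (18), $\Phi$ changes by at most $n^{-\eta/8+o(1)}$. By its formula, $\Psi$ changes by at most $n^{\nu-\eta/4+o(1)}$. Estimate (17) applies to the final configuration. This proves (a).

### 7.3 Test functions and tightness

If $D$ is the disc in (b), then
$$\langle h_\delta,f\rangle=\frac1{|D|}\iint_{D^2}\big(h_\delta(\xi')-h_\delta(\xi)\big)f(\xi')\,d\xi\,d\xi'.$$
The moment in (b) is therefore an integral over $D^{2k}$ of correlations $\Phi$ at scale $n\asymp1/\delta$. Outside a set of measure $O(\delta^{\eta/4})$, estimate (17) applies, and rounding to the lattice changes $\Psi$ negligibly. On the exceptional set $|\Phi|\le\delta^{-o(1)}$ by Lemma 7. The integral of $|\Psi|$ over that set is $O(\delta^{\eta/8})$, because $\Psi\in L^2(D^{2k})$. This proves (b).

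By scaling, (b) holds for discs of any fixed radius. The method of moments then gives joint Gaussian convergence for bounded, compactly supported test functions of integral zero.

Let $\varphi$ be a measure as in (c). By Theorem 2, for $\xi\ne\xi'$,
$$\mathbb E\big(h_\delta(\xi)-h_\delta(\xi')\big)^2+\frac{\sigma^2}\pi\log\delta-C_\Delta\longrightarrow\frac{\sigma^2}\pi\log|\xi-\xi'|.$$
The left side is bounded in modulus by $C(1+|\log|\xi-\xi'||)$. By dominated convergence,
$$\mathbb E\langle h_\delta,\varphi\rangle^2\to\mathbb E\langle\sigma\Gamma,\varphi\rangle^2.$$
Apply this to $\varphi$ minus a mollification of $\varphi$. The logarithmic energy of this difference tends to zero with the mollification radius. So Gaussian convergence extends to $\varphi$, and jointly by linearity.

Finally, normalise $h_\delta$ to have mean zero on the unit disc. For a compactly supported wavelet $\psi$ of integral zero,
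$$4^j\langle h_\delta,\psi(2^j(\cdot-\xi))\rangle=\langle h_{2^j\delta},\psi(\cdot-2^j\xi)\rangle .$$
All moments of this variable are bounded uniformly in $j$, $\xi$ and $\delta$. This follows from (b) when $2^j\delta\le1$, and from the bounded increments of $h$ otherwise. The coefficients of the scaling function have locally bounded moments by (b). The criterion of Furlan and Mourrat [12, Theorem 1.1] says that such bounds on $p$-th moments imply tightness in $\mathcal C^\alpha_{\rm loc}(\mathbb R^2)$ for $\alpha<-2/p$. Since $p$ is arbitrary, (c) follows. ∎

## References

1. H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.
2. OpenAI, *The Gaussian free field limit of the balanced six-vertex model with variance multiplier 1/arcsin(c/2)*, preprint, 23 September 2026, github.com/openai/math, result 225.
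3. E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu, *Conformal invariance of the six-vertex model's height function*, arXiv:2610.07454.
4. H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, *On the six-vertex model's free energy*, Comm. Math. Phys. 395 (2022); arXiv:2012.11675.
5. R. J. Baxter, *Exactly Solved Models in Statistical Mechanics*, Academic Press, 1982.
6. R. Kenyon, *Dominos and the Gaussian free field*, Ann. Probab. 29 (2001).
7. A. Giuliani, V. Mastropietro, F. L. Toninelli, *Height fluctuations in interacting dimers*, Ann. Inst. H. Poincaré Probab. Stat. 53 (2017); *Non-integrable dimers: universal fluctuations of tilted height profiles*, Comm. Math. Phys. 377 (2020).
8. P. Falco, *Arrow-arrow correlations for the six-vertex model*, Phys. Rev. E 88 (2013).
9. P. P. Kulish, N. Yu. Reshetikhin, E. K. Sklyanin, *Yang–Baxter equation and representation theory I*, Lett. Math. Phys. 5 (1981); Yu. G. Stroganov, *A new calculation method for partition functions in some lattice models*, Phys. Lett. A 74 (1979).
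10. H. B. Thacker, *Corner transfer matrices and Lorentz invariance on a lattice*, Physica D 18 (1986).
11. C. Destri, H. J. de Vega, *Light-cone lattice approach to fermionic theories in 2D*, Nucl. Phys. B 290 (1987).
12. M. Furlan, J.-C. Mourrat, *A tightness criterion for random fields, with application to the Ising model*, Electron. J. Probab. 22 (2017).
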